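\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem*{envthm}{Envelope Theorem}
\newtheorem*{wtthm}{Weight Theorem}
\newtheorem*{parthm}{Parabolic Rank Theorem}
\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}\newcommand{\OS}{\mathcal O_S}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\ab}{\mathrm{ab}}

\begin{document}
\title{Higher Finiteness Properties of Non-Reductive Arithmetic Groups in
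Positive Characteristic:\\ the Envelope Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Let $\Gamma$ be an $S$-arithmetic subgroup of a connected linear algebraic
group with split unipotent radical over a global function field. We prove that
its finiteness length is the smaller of two numbers: the one that the Rank
Theorem assigns to the reductive quotient, and the compactness length of the
locally compact group in which $\Gamma$ is a lattice. For coefficients in which
the characteristic is invertible, we obtain a closed formula in ranks and
weights. For parabolic subgroups and for Abels' groups, the same formula gives
the finiteness length itself.
\end{abstract}

\noindent
Fix a global function field $K$ of characteristic $p$ and a finite non-empty
set $S$ of places. Write $\OS$ for the $S$-integers and
$K_S=\prod_{v\in S}K_v$. Throughout, $\cG$ is a connected linear algebraic
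$K$-group whose unipotent radical $\cU$ is defined and split over $K$. This
includes all connected groups defined over a finite field and all
$K$-parabolic subgroups of reductive groups. We put $\cL=\cG/\cU$ and do not
assume that $\cL$ lifts to $\cG$. Let $\Gamma\le\cG(K)$ be $S$-arithmetic. It
is a discrete subgroup of its \emph{envelope}
\[
 G=\Big\{g\in\cG(K_S)\ \Big|\ \prod_{v\in S}|\chi(g_v)|_v=1
 \text{ for all $K$-characters $\chi$ of $\cG$}\Big\}.
\]

The \emph{finiteness length} $\phi(\Gamma)$ is the supremum of the $m$ for
which $\Gamma$ is of type $\mathrm F_m$. Using type $\mathrm{FP}_m$ over a
non-zero commutative ring $R$ instead, one gets $\phi_R(\Gamma)$. The
compactness properties of Abels and Tiemeyer \cite{AT} extend these notions to
locally compact groups, and $\phi\le\phi_\Z\le\phi_R$ always holds.

For a semisimple $K$-group $\cM$, let $d(\cM)$ be the sum of its $K_v$-ranks
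over $v\in S$. Let $d$ be the minimum of $d(\cM)$ over the $K$-isotropic almost
$K$-simple factors $\cM$ of $[\cL,\cL]$, with $\min\emptyset=\infty$. The Rank
Theorem of Bux, K\"ohl and Witzel \cite{BKW} says that $\phi(\Gamma)=d-1$ if
$\cU$ is trivial. We remove this restriction.

\begin{envthm}
We have $\phi(\Gamma)=\min\{d-1,\ \phi(G)\}$. The same formula holds for
$\phi_\Z$, and for $\phi_R$ if $p$ is invertible in $R$.
\end{envthm}

Thus the cusps of $\Gamma\backslash G$ contribute the number $d-1$ and nothing
else. To evaluate the other term, choose for each $v\in S$ a minimal
$K_v$-parabolic subgroup of $\cG$, with unipotent radical $\cN_v\ge\cU$ and
maximal $K_v$-split torus $\cT_v$. Put $N=\prod_v\cN_v(K_v)$ and
$T=\prod_v\cT_v(K_v)$. Evaluating cocharacters at uniformizers gives a free
abelian lattice $\tilde Q\le T$. We set
\[
 Q=\tilde Q\cap G,\qquad V=Q\otimes\R,\qquad B=N\rtimes Q .
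\]
The group $B$ is closed and cocompact in $G$. A \emph{ray} is a set
$\rho=\R_{>0}\alpha$ with $\alpha\in V^*$; we allow $\alpha=0$. For
$\alpha\ne0$, let $N_\rho$ consist of the elements of $N$ that are contracted
to $1$ by all $q\in Q$ with $\alpha(q)<0$. For $\alpha=0$, let $N_\rho$ be the
centralizer of $Q$ in $N$. We call $\rho$ a \emph{weight} if $N_\rho\ne1$, and
a \emph{principal weight} if the image of $N_\rho$ in
$N^{\ab}=N/\overline{[N,N]}$ is not compact. Let $\tau$ be the least $k\geq1$
such that $0\in\rho_1+\dots+\rho_k$ for some principal weights $\rho_i$. Define
$\tau_*$ in the same way from all weights.

\begin{wtthm}
If $p$ is invertible in $R$, then
\[
 \phi_R(\Gamma)=\min\{d,\tau\}-1 .
\]
Moreover, $\min\{d,\tau_*\}-1\le\phi(\Gamma)\le\min\{d,\tau\}-1$.
\end{wtthm}

We show that the upper bound for $\phi(\Gamma)$ is attained by horospherical
subgroups of semisimple groups (Theorem~\ref{horo}). The main case is the
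following.

\begin{parthm}
Let $\cP$ be a $K$-parabolic subgroup of a connected semisimple $K$-group
$\cH$. Then
\[
 \phi(\cP(\OS))=\min_{\cM}d(\cM)-1,
\]
where $\cM$ runs through the $K$-isotropic almost $K$-simple factors of the
Levi subgroups of all $K$-parabolics $\cP'$ with $\cP\le\cP'\le\cH$.
\end{parthm}

For block triangular matrices in $\mathrm{SL}_n$ with block sizes
$n_1,\dots,n_k$, this equals $e|S|-1$, where $e+1$ is the least number $\ge2$
among the $n_i$ and the $n_i+n_{i+1}$. Another case is Abels' group
$\mathbf A_n$ of upper triangular $n\times n$ matrices whose first and last
diagonal entries are $1$. For $n\ge2$ we find
\[
 \phi(\mathbf A_n(\OS))=\min\{n-2,\ |S|-1\}.
\]

We do not obtain a closed formula for $\phi(G)$ in general, and principal
weights cannot supply one. Indeed, let $n\ge4$ and $|S|\ge3$. Dividing
$\mathbf A_n$ by its center changes neither $d$ nor the principal weights. But
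it destroys finite presentability, since the center $\OS$ is not finitely
generated.

Over number fields, M.\,Kneser \cite{Kn} reduced finite presentability of
$\Gamma$ to a question on locally compact groups in 1964. H.\,Abels \cite{Ab}
answered that question in terms of weights, and A.\,Tiemeyer \cite{Ti} extended
Kneser's reduction to all $\mathrm F_m$. The Envelope Theorem is the function
field counterpart of the reduction of Kneser and Tiemeyer.

Over function fields, earlier exact computations for non-reductive groups
concern soluble ones. K.-U.\,Bux \cite{Bu97} and D.\,Kochloukova \cite{Ko}
treated metabelian groups, and Bux \cite{Bu04} showed that Borel subgroups of
Chevalley groups have finiteness length $|S|-1$. Y.\,Santos Rego \cite{SR}
extended this to further soluble groups, using a lower bound of Bestvina, Eskin
and Wortman. He records the case of parabolic subgroups as an open problem. He
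also conjectures a formula for $\phi(\mathbf A_n(\,\cdot\,))$ over finitely
generated rings, which the result above confirms for the rings $\OS$.

From \cite{BKW} we use reduction theory and the negative half of the Rank
Theorem. Its positive half is the case $\cU=1$ of our argument.

\section{Reduction theory}\label{sec:red}

Let $Y$ be the product over $v\in S$ of the Bruhat--Tits buildings of
$\cL^{\ad}$ over $K_v$. Since $\cU$ is split, $\cG\to\cL$ has a section as a
morphism of $K$-varieties. So it is surjective on $K_S$-points and maps
$\Gamma$ onto an $S$-arithmetic group. The group $G$ acts on $Y$, preserves the
irreducible factors, and is transitive on apartments and on chambers at
infinity. Fix a vertex $o\in Y$.

Our Busemann functions increase towards their centers. They are $1$-Lipschitz,
concave, and affine on cells. We call one \emph{broad} if the irreducible
factors of $Y$ on which it is non-constant have total dimension at least $d$.

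\begin{observation}\label{linear}
Let $F$ be the distance from a closed convex subset of a euclidean space, and
let $D>0$. Suppose $F(y_0)\ge D^2+D$. Let $y_*$ be the point of the set closest
to $y_0$, and $\nu$ the unit vector from $y_*$ towards $y_0$. Then
$|F(y)-\langle y-y_*,\nu\rangle|\le1$ on the $D$-ball about $y_0$.
\end{observation}
\begin{proof}
The value $F(y)$ lies between $\langle y-y_*,\nu\rangle$ and $|y-y_*|$.
\end{proof}

\begin{prop}\label{reduction}
For a suitable metric on $Y$, and after replacing $\Gamma$ by a subgroup of
finite index, there is a compact $G$-invariant set $\Theta\subseteq\partial Y$
of centers of broad Busemann functions with the following property. For every
$D$ there are a $\Gamma$-invariant $1$-Lipschitz function
$f\colon Y\to[0,\infty)$ and a number $t$ such that:
\begin{enumerate}
\item $\Gamma$ acts cocompactly on $\{g\in G\mid f(go)\le h\}$ for every $h$;
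\item if $f(y)\ge t$, then on the $D$-ball about $y$ the function $f$ differs
by at most $1$ from a Busemann function with center in $\Theta$.
\end{enumerate}
\end{prop}
\begin{proof}
The group $\cL^{\ad}$ is a product of Weil restrictions of absolutely simple
groups. For an isotropic one, with euclidean building $Y_i$ and rational
spherical building $\Delta_i$, the following is proved in
\cite[Sections 1, 2 and 12]{BKW}. There is an isometric embedding
$\Delta_i\to\partial Y_i$, equivariant for the rational points, such that each
simplex is fixed by the $K_S$-points of its parabolic. Busemann functions
centered in $\Delta_i$ are non-constant on every irreducible factor of $Y_i$.
Given $D$, there are Busemann functions $\beta_w$ centered at the vertices $w$
of $\Delta_i$, a constant $t_i$, and a $1$-Lipschitz function
$\hat h_i\colon Y_i\to[0,\infty)$. It is invariant under the arithmetic group
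and has cocompact sublevel sets. For each $D$-ball there is a chamber $c$ of
$\Delta_i$ such that, for all $y$ in the ball, $\hat h_i(y)$ is the distance
from $y$ to the set $\{\beta_w\le t_i\text{ for all }w\in c\}$. This distance
is taken in any apartment that contains $y$ and has $c$ in its boundary.

Put $f=(\sum_i\hat h_i^2)^{1/2}$. Let $\Delta$ be the join of the $\Delta_i$
and $\Theta=\cL(K_S)\Delta$. This is the orbit of one closed chamber, which is
fixed by a cocompact subgroup. Hence $\Theta$ is compact.

On a $D$-ball we have $f=F\circ\pi_c$ for some chamber $c$ of $\Delta$. Here
$\pi_c=(\beta_w)_{w\in c}$ is a $1$-Lipschitz map to a euclidean space, which
is an orthogonal projection on each apartment with $c$ in its boundary, and $F$
is the distance from an orthant. The affine function of
Observation~\ref{linear} pulls back to a Busemann function centered in $c$.
This proves (2).

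The arithmetic groups of the anisotropic factors are cocompact. So is that of
the torus $\cL/[\cL,\cL]$ in its envelope. The central isogeny
$\cL\to\cL^{\ad}\times\cL/[\cL,\cL]$ is proper on $K_S$-points and maps
$S$-arithmetic groups onto $S$-arithmetic groups \cite[Satz~1]{Be}. Finally,
$\Gamma\cap\cU(K_S)$ is cocompact in $\cU(K_S)$. Together these give (1).
\end{proof}

\section{A blueprint: coarse Morse theory}\label{sec:morse}

Let $H$ be a second countable, totally disconnected, locally compact group.
Let $Z$ be its quotient by a compact open subgroup, with an $H$-invariant
metric whose balls are finite. For $A\subseteq Z$, the Rips complex $E_r(A)$
has as simplices the subsets of $A$ of diameter at most $r$. We write $E_r$ for
$E_r(Z)$. Then $\phi(H)\ge m$ if and only if for each $r$ there is an $r'$ such
that spheres of dimension $<m$ in $E_r$ are null-homotopic in $E_{r'}$
\cite{AT,Br}. For $\phi_R$ one uses reduced $R$-cycles.

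These conditions are invariant under coarse equivalence. In particular
$\phi(G)=\phi(B)$. For a closed subgroup $H_0\le H$, they can be tested on the
complexes $E_r(A)$, where $A$ runs through the non-empty finite unions of
$H_0$-orbits in $Z$.

Let $\cE$ be a non-empty set of $1$-Lipschitz functions $Z\to\R$, all unbounded
below. Assume that $\cE$ is invariant under $H$ and under adding constants, and
that modulo constants it is compact for pointwise convergence.

We call $\cE$ \emph{$k$-good} if for every $r$ there are $r'$ and $\lambda$
such that, for all $\beta\in\cE$, spheres of dimension $<k$ in
$E_r(\beta\le0)$ are null-homotopic in $E_{r'}(\beta\le\lambda)$. This implies
$\phi(H)\ge k$.

We say that $\cE$ \emph{cuts out} $H_0$ if for every $D$ there are an
$H_0$-invariant $1$-Lipschitz function $f\colon Z\to[0,\infty)$ and a number
$t$ as follows. Each sublevel set of $f$ consists of finitely many
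$H_0$-orbits. On the $D$-ball about any $z$ with $f(z)\ge t$, the function $f$
differs by at most $1$ from a member of $\cE$.

The next lemma adapts the pushing argument of Bieri and Renz \cite{BR}.

\begin{lemma}\label{morse}
Suppose that $\cE$ is $k$-good and cuts out $H_0$. Then $\phi(H_0)\ge k$. If
$\phi(H_0)\ge k+1$, then also $\phi(H)\ge k+1$. The same holds for $\phi_R$,
with goodness defined by $R$-cycles.
\end{lemma}
\begin{proof}
Put $r_0=0$, and let $r_{j+1}\ge r_j$ be the parameter that goodness assigns to
$r_j$. Let $\lambda\ge0$ serve for $r_0,\dots,r_{k-1}$. Fix $r\ge r_k$ and put
$\mu=k(\lambda+3)+3$.

Suppose that a function $\beta_s\in\cE$ has been assigned to each simplex $s$
of the $k$-skeleton $E_r^{(k)}$. We build a cellular self-map $\psi$ of this
skeleton that takes $j$-simplices into $E_{r_j}$. For a vertex $z$, choose
$\psi(z)$ with $\beta_z(\psi(z))<\beta_z(z)-\mu$. For a $j$-simplex $s$ with
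$j\ge1$, use goodness to extend $\psi$ from $\partial s$ to $s$ so that
\begin{equation}\label{lag}
 \max\beta_s(\psi(s))<\max\beta_s(\psi(\partial s))+\lambda+1 .
\end{equation}
Maxima are taken over the vertices of the smallest subcomplex containing the
image.

We may draw all these choices from the $H$-translates of a finite list that is
independent of the $\beta_s$. For vertices this follows from compactness of
$\cE$. If it holds below dimension $j$, then local finiteness leaves only
finitely many possibilities for $\psi|\partial s$ up to translation. For each
of them, a given extension satisfies \eqref{lag} for an open set of functions
$\beta_s$, so finitely many extensions suffice. Hence there is a $D\geq r$,
independent of the $\beta_s$, such that $\psi(s)$ lies within distance $D$ of
each vertex of $s$.

Now choose $f$ and $t$ for this $D$. Call $s$ \emph{high} if $f\ge t$ on all
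its vertices. For high $s$, let $\beta_s$ approximate $f$ on the $D$-ball about
a vertex of $s$. For other $s$, choose $\beta_s$ arbitrarily. By induction, a
high $j$-simplex satisfies
\[
 \max f(\psi(s))\le\max f(s)-\mu+2+j(\lambda+3)\le\max f(s)-1 .
\]
Other simplices satisfy $\max f(\psi(s))\le t+D$. So for $h\ge t+D$ the map
$\psi$ preserves $E_r(f\le h)^{(k)}$, and its iterates move any compact subset
of $E_r^{(k)}$ into $E_r(f\le t+D)$. Also, $\psi$ is homotopic to the identity
in $E_{r+2D}$, by a homotopy that keeps $s$ inside the simplex spanned by its
$D$-neighborhood. This homotopy raises $f$ by at most $D$.

Let $r_*$ be given, and let $A$ be a finite union of $H_0$-orbits. Take
$r\ge r_k$ so that spheres of dimension $<k$ in $E_{r_*}$ bound discs in $E_r$.
Construct $f$ and $\psi$, and take $h\ge t+D$ with $f\le h$ on $A$. A sphere in
$E_{r_*}(A)$ is homotopic in $E_{r+2D}(f\le h+D)$ to all its images under
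powers of $\psi$. A high power moves a filling disc into $E_r(f\le h)$. Thus
$\phi(H_0)\ge k$.

Finally, every sphere of dimension $\le k$ in $E_r$ is homotopic in $E_{r+2D}$
to one in $E_r(f\le t+D)$. If $\phi(H_0)\ge k+1$, all these spheres die in a
single $E_{r'}$. For $\phi_R$, use chain maps and chain homotopies throughout.
\end{proof}

Proposition~\ref{reduction} says that broad Busemann functions cut out $\Gamma$
from $G$. So the Envelope Theorem comes down to their goodness. The difficulty
is that $G$ does not act properly on $Y$. In Sections~\ref{sec:weights}
and~\ref{sec:sheets} we replace $Y$ by proper $B$-complexes that are assembled
from flat convex pieces. Section~\ref{sec:horoballs} moves a horoball into a
position where these pieces control its complement. The first two theorems
follow in Sections~\ref{sec:env} and~\ref{sec:wt}. The last two sections treat
horospherical subgroups.

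\section{Weights}\label{sec:weights}

In this section and the next, up to Corollary~\ref{cells}, $Q$ may be any
subgroup of $\tilde Q$.

The split soluble group $\cN_v\rtimes\cT_v$ embeds in a group of upper
triangular matrices, with $\cT_v$ diagonal \cite[\S15]{Bo}. So $N$ is a closed
subgroup of a product $\hat N$ of full unitriangular groups over the $K_v$.
Number the positions $(v,i,j)$ with $i<j$ by $a=1,\dots,n$, so that
$\ell_a=j-i$ is non-decreasing. Write $u[a]$ for the entry of $u$ at $a$. The
subgroups
\[
 \hat N^a=\{u\mid u[b]=0\text{ for all }b<a\}
\]
form a central series, and $u\mapsto u[a]$ is a homomorphism on $\hat N^a$ with
kernel $\hat N^{a+1}$.

Conjugation by $T$ multiplies $u[a]$ by a character $\chi_a$. Define
$\alpha_a\in V^*$ by $\alpha_a(q)=\log|\chi_a(q)|$, and let
$\rho_a=\R_{>0}\alpha_a$. Let $C\subseteq V^*$ be a convex cone, not
necessarily closed. For $M\le\hat N$ we have the subgroup
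\[
 M_C=\{u\in M\mid u[a]=0\text{ whenever }\alpha_a\notin C\}.
\]
For rays this agrees with the definition of $N_\rho$ above. Call $M$
\emph{graded} if, for each $a$ and each $u\in M\cap\hat N^a$, some
$u'\in M_{\rho_a}\cap\hat N^a$ has $u'[a]=u[a]$.

\begin{lemma}\label{graded}
\begin{enumerate}
\item If $M$ is graded, then multiplication $\prod_\rho M_\rho\to M$ is
bijective for every ordering of the rays.
\item Intersections of graded subgroups are graded.
\item Every $T$-invariant subgroup of $\hat N$ is graded. In particular, $N$ is
graded.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A factorization modulo $\hat N^a$ is improved to one modulo $\hat N^{a+1}$
by changing the factor in $M_{\rho_a}$. Suppose $\prod u_\rho=\prod u'_\rho$
and that all $u_\rho^{-1}u'_\rho$ lie in $\hat N^a$. For $\rho\ne\rho_a$ they
then lie in $\hat N^{a+1}$, and hence so does the remaining one. This gives
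uniqueness.

(2) By (1), applied to $\hat N$ and the $\hat N^a$, a subgroup is graded
exactly if it contains the factors of each of its elements.

(3) Extend $\chi_a$ to a ring homomorphism $\Z[T]\to K_v$. If $\chi_a$ is
trivial, the image is $\mathbb F_p$. Otherwise it is generated by the $e$-th
powers for some $e=p^se'$ with $p\nmid e'$. All principal units are $e'$-th
powers, so the image is the field $K_v^{p^s}$. Thus the kernel $\mathfrak m_a$
is a maximal ideal. If $\mathfrak m_a=\mathfrak m_b$, then an isomorphism of
the image fields takes $\chi_a$ to $\chi_b$. Isomorphisms of local function
fields respect the valuations, so $\rho_a=\rho_b$.

Fix $a$ and put $\rho=\rho_a$. By the Chinese remainder theorem there are
$t_1,\dots,t_k\in T$ with $\sum_i\chi_a(t_i)=1$ and with $\sum_i\chi_b(t_i)=0$
whenever $\rho_b\ne\rho$. The map $u\mapsto\prod_it_iut_i^{-1}$ preserves
$M\cap\hat N^a$ and fixes the entry at $a$ of its elements. For every $b$ it
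takes $\hat N_\rho\hat N^b$ into $\hat N_\rho\hat N^{b+1}$, because $\hat N^b$
is central modulo $\hat N^{b+1}$. Applying it $n$ times to $u$ gives $u'$.
\end{proof}

The factors $u_\rho$ depend polynomially on $u$. Applying (3) to
$\overline{[N,N]}$, we see that $N^{\ab}$ is the topological direct product of
the images $N^{\ab}_\rho$ of the $N_\rho$. For $\rho\ne\{0\}$, an element of
$Q$ contracts $N^{\ab}_\rho$. So this group is trivial unless $\rho$ is
principal.

\section{Complexes of sheets}\label{sec:sheets}

A \emph{graded family} consists of compact open graded subgroups $N_x\le N$,
for $x\in V$, with two properties. First, $qN_xq^{-1}=N_{x+q}$ for $q\in Q$.
Second, $(N_x)_{\rho_a}$ is a non-decreasing, right-continuous step function of
$\alpha_a(x)$. Our main examples are the families
\[
 N_{x,r}=\{u\in N\mid\log|u[a]|\le\alpha_a(x)+r\ell_a\text{ for all }a\},
 \qquad r\in\R .
\]
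These groups are graded by Lemma~\ref{graded}, as the same inequalities define
a graded subgroup of $\hat N$.

Given a graded family, let $X$ be the quotient of $N\times V$ in which $(u,x)$
is identified with $(u',x)$ when $uN_x=u'N_x$. Subdivide $V$ by a locally
finite $Q$-invariant hyperplane arrangement with bounded cells on whose
interiors $N_x$ is constant. This makes $X$ a polyhedral complex, on which $B$
acts cocompactly with compact open stabilizers. It is covered by the
\emph{sheets} $uV=\{(u,x)\mid x\in V\}$. For $M\le N$, let $MV$ be the union of
the $uV$ with $u\in M$. We write $X_r$ for the complex of $(N_{x,r})_x$. There
are projections $X_r\to X_{r'}$ for $r\le r'$.

Spaces of this kind go back to \AA berg \cite{Aa} and to Abels and Holz
\cite{AH}. The next lemma is modeled on the way von Heydebreck and Schulz
assemble spherical buildings from apartments; see \cite[Section~4]{BKW}.

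Let $M\le N$ be graded. For each $a$, choose representatives in $M_{\rho_a}$
for the cosets of $M\cap\hat N^{a+1}$ in $M\cap\hat N^a$. Include $1$ among
them, and well-order them with $1$ first. Every $u\in M$ is a unique product
$u_1\cdots u_n$ of representatives, and we well-order $M$ lexicographically.
Let $C(u)$ be the closed convex cone generated by $0$ and the $\alpha_a$ with
$u_a\ne1$. For a closed convex cone $C$, we have $u\in M_C$ if and only if
$C(u)\subseteq C$. Put
\[
 \Omega_u=\{x\in V\mid u\text{ is the least element of }u(M\cap N_x)\}.
\]
Then $uV$ meets the union of the earlier sheets of $MV$ exactly in
$u(V\setminus\Omega_u)$.

\begin{lemma}\label{shelling}
\begin{enumerate}
\item The set $\Omega_u$ is empty or has the form
$\{x\mid\alpha_a(x)<t_a\text{ whenever }u_a\ne1\}$ with real numbers $t_a$.
\item The least element $u'$ of $u(M\cap N_x)$ satisfies
$C(u')\subseteq C(u)$.
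\end{enumerate}
\end{lemma}
\begin{proof}
Let $I_a(x)$ be the group of entries $g[a]$ with
$g\in M\cap N_x\cap\hat N^a$. Since $M\cap N_x$ is graded, it suffices to take
$g\in N_{\rho_a}$. So $I_a(x)$ is a non-decreasing, right-continuous step
function of $\alpha_a(x)$.

Right multiplication by $g\in M\cap\hat N^a$ leaves $u_1,\dots,u_{a-1}$ alone
and adds $g[a]$ to $u_a[a]$. Hence $x\in\Omega_u$ if and only if, for every
$a$, the element $u_a$ is the least representative whose entry lies in
$u_a[a]+I_a(x)$. For $u_a=1$ this is no condition. For $\alpha_a=0$ it is
independent of $x$. In the remaining case it confines $\alpha_a(x)$ to an open
initial segment of $\R$. That segment is proper, since $u_a\in N_x$ once
$\alpha_a(x)$ is large. This proves (1).

If $u$ is not least, take the first $a$ at which the condition fails. Then
$u_a\ne1$, and we can repair the condition by an element
$g\in M_{\rho_a}\le M_{C(u)}$. After at most $n$ steps we reach $u'$ without
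leaving $M_{C(u)}$.
\end{proof}

\begin{observation}\label{convex}
Let $\Omega\subseteq V$ be non-empty, open and convex, with recession cone $P$.
If $P$ is a linear subspace of codimension $e$, then $V\setminus\Omega$ is
homotopy equivalent to $S^{e-1}$. Otherwise it is contractible.
\end{observation}
\begin{proof}
Radial projection from a point of $\Omega$ shows
$V\setminus\Omega\simeq V\setminus P$. If $\xi\in P$ and $-\xi\notin P$, then
$V\setminus P$ is star-shaped about $-\xi$.
\end{proof}

Up to homotopy, gluing in $V$ along $V\setminus\Omega$ therefore attaches an
$e$-cell in the first case and does nothing in the second. The recession cone
of a non-empty $\Omega_u$ is the polar of $C(u)$.

\begin{cor}\label{cells}
Up to homotopy, adding the sheet $uV$ does nothing or attaches one cell of
dimension $\dim C(u)$. The latter happens only if $C(u)$ is a linear
subspace.\qed
\end{cor}

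We now compare the $X_r$ with the Rips complexes $E_r$ of $G$.

\begin{lemma}\label{compare}
Each $E_r$ admits a $B$-map to some $X_s$, and each $X_s$ admits a $B$-map to
some $E_{r'}$. After the parameters are increased, both composites are
homotopic to the canonical maps. Hence $\phi(G)$ and $\phi_R(G)$ can be
computed from the system $(X_r)$.
\end{lemma}
\begin{proof}
A compact subgroup $B_0\le B$ lies in $N$. For large $s'$, a given compact set
of $B_0$-fixed points in $X_s$ is mapped into the non-empty convex set
$\{(1,x)\mid B_0\le N_{x,s'}\}$ of fixed points in $X_{s'}$. A compact set of
fixed points in $E_r$ lies in a $B_0$-invariant simplex of some $E_{r'}$, whose
fixed set is also non-empty and convex. After barycentric subdivision, maps and
homotopies can thus be built one orbit of cells at a time. There are only
finitely many orbits.
\end{proof}

\section{Complements of horoballs}\label{sec:horoballs}

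We use apartments in general position, as Abramenko \cite{Abr} and Young
\cite{Yo} do in their work on opposite chambers and horospheres.

\begin{lemma}\label{generic}
Let $\beta$ be a Busemann function on $Y$ centered in the closed chamber $b$ at
infinity. Let $Y_1$ be the product of the irreducible factors on which $\beta$
is non-constant. There is an apartment all of whose chambers at infinity are
opposite $b$. In any such apartment, the superlevel sets of $\beta$ have
bounded projection to $Y_1$.
\end{lemma}
\begin{proof}
For a given chamber $c$, the condition that $gc$ be opposite $b$ is non-empty
and Zariski open in $g$. We impose finitely many such conditions, and
$\cL(K_v)$ is Zariski dense. This proves existence.

For the second claim we may assume that $Y=Y_1$ is irreducible. Chambers at
infinity then have diameter less than $\pi/2$. Every boundary point of the
apartment shares a chamber with an antipode of the center, so it makes an
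obtuse angle with the center. Thus the concave function $\beta$ tends to
$-\infty$ along every ray in the apartment.
\end{proof}

Let $\Sigma\subseteq Y$ be the apartment of the tori $\cT_v$. The action of $Q$
on $\Sigma$ extends to a linear surjection $x\mapsto\bar x$ from $V$ to the
translations of $\Sigma$. Every compact subset of $N$ fixes a sector of
$\Sigma$ pointwise.

\begin{lemma}\label{position}
Let $\beta$ and $Y_1$ be as above. There is a compact set $J\subseteq G$ such
that for every compact subgroup $M\le N$, some $g\in J$ has the following
property: for all $u\in M$, the superlevel sets of $\beta\circ gu$ on $\Sigma$
have bounded projection to $Y_1$.
\end{lemma}
\begin{proof}
Let $\Sigma_1$ be the projection of $\Sigma$ to $Y_1$. By Lemma~\ref{generic},
some $\beta\circ g_0$ has bounded superlevel sets on $\Sigma_1$. Let $A$ be a
compact neighborhood of the set where it is maximal. Choose $q\in Q$ so that
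$qMq^{-1}$ fixes $A$ pointwise. For $u\in M$, the concave function
$\beta\circ g_0quq^{-1}$ on $\Sigma_1$ agrees with $\beta\circ g_0$ on $A$. So
it has the same compact set of maxima, and its superlevel sets are bounded.
Thus $g=g_0q$ has the required property.

The property persists if $g$ is multiplied on the left by an element fixing the
center of $\beta$. Such elements form a cocompact subgroup, as they include a
conjugate of $B$.
\end{proof}

Choose $Z$ for $G$ so that $g\mapsto go$ induces a $1$-Lipschitz map $Z\to Y$.
We pull functions on $Y$ back to $Z$.

\begin{prop}\label{good}
If $k\le d-1$ and $\phi(G)\ge k$, then the Busemann functions with center in
$\Theta$ form a $k$-good set. The same holds homologically if
$\phi_R(G)\ge k$.
\end{prop}
\begin{proof}
Given $r$, choose $r_1$ so that spheres of dimension $<k$ in $E_r$ bound in
$E_{r_1}$. Choose $B$-maps $\iota\colon E_{r_1}\to X_s$ and
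$\kappa\colon X_s\to E_{r_2}$. Since $V/Q$ is compact, there is a point
$o_s\in\Sigma$ such that $N_{x,s}$ fixes $o_s+\bar x$ for all $x$. We obtain a
$B$-map
\[
 \pi\colon X_s\to Y,\qquad (u,x)\mapsto u(o_s+\bar x),
\]
which takes each sheet affinely onto an apartment. By cocompactness, $\iota$
and $\kappa$ commute with the maps to $Y$ up to an error of at most some
$\lambda$. Also, $\kappa\iota$ moves points a bounded distance. These bounds
depend only on $r$.

Let $\beta$ be broad, and let $\sigma$ be a sphere of dimension $<k$ in
$E_r(\beta\le0)$. It bounds a disc $\delta$ in $E_{r_1}$. With $J$ as in
Lemma~\ref{position}, the compact set $\iota(J^{-1}\delta)$ lies in $MV$ for
$M=N_{0,s'}$ and $s'$ large. Choose $g\in J$ for this $M$. Replace $\beta$,
$\sigma$, $\delta$ by $\beta\circ g$, $g^{-1}\sigma$, $g^{-1}\delta$.

Now $\iota\delta$ is a disc in $MV$ with boundary in
$A=MV\cap\{\beta\pi\le\lambda\}$. Subdivide so that $A$ is a subcomplex. Build
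$MV$ from $A$ by adding the sheets in order. The new part of $uV$ is
\[
 \Omega_u\cap\{x\mid\beta(u(o_s+\bar x))>\lambda\}.
\]
This set is open and convex, and its image in $\Sigma_1$ is bounded. If it is
non-empty, its recession cone therefore lies in a subspace of codimension
$\dim Y_1\ge d$. By Observation~\ref{convex}, the pair $(MV,A)$ is
$(d-1)$-connected.

As $\dim\delta\le d-1$, the sphere $\iota\sigma$ bounds a disc in $A$. Hence
$\kappa\iota\sigma$ is null-homotopic in $E_{r_2}(\beta\le2\lambda)$. The
straight line homotopy joins it to $\sigma$ in $E_{r'}(\beta\le2\lambda)$,
where $r'$ depends only on $r$. For cycles the proof is the same.
\end{proof}

\section{Proof of the Envelope Theorem}\label{sec:env}

If $d=\infty$, then $f=0$ in Proposition~\ref{reduction}. So $\Gamma$ is
cocompact in $G$, and we are done. Assume $d<\infty$.

Let $p$ be invertible in $R$. The group $\Gamma\cap\cU(K)$ is a locally finite
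$p$-group, so taking its coinvariants is exact on $R\Gamma$-modules. Hence
$\phi_R(\Gamma)\le\phi_R(\cL(\OS))$. Up to finite kernel and finite index,
$\cL(\OS)$ has as a direct factor an arithmetic subgroup of an absolutely
simple isotropic group with rank sum $d$. By \cite[Section~10]{BKW}, its
building has a cocompact filtration whose steps attach $d$-cells up to
homotopy, non-trivially at infinitely many stages. Brown's criterion \cite{Br}
shows that this factor is not of type $\mathrm{FP}_d$ over any non-zero ring.
Thus $\phi_R(\Gamma)\le d-1$. Taking $R=\Q$ gives
$\phi(\Gamma)\le\phi_\Z(\Gamma)\le d-1$.

Put $k=\min\{d-1,\phi(G)\}$. By Propositions~\ref{reduction} and~\ref{good},
Lemma~\ref{morse} applies to $\Gamma\le G$. So $\phi(\Gamma)\ge k$. If $k=d-1$,
we have just seen that equality holds. Otherwise $k=\phi(G)$, and the second
part of the lemma rules out $\phi(\Gamma)\ge k+1$. The same argument applies to
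$\phi_\Z$ and $\phi_R$.\qed

\section{Proof of the Weight Theorem}\label{sec:wt}

If $u\ne1$ and $C(u)$ is a linear subspace, then $\tau_*\le\dim C(u)+1$ by
Carath\'eodory's theorem. By Corollary~\ref{cells}, each $X_r$ is
$(\tau_*-2)$-connected, so $\phi(G)\ge\tau_*-1$. In view of the Envelope
Theorem, it remains to prove $\phi_R(G)=\tau-1$ when $p$ is invertible in $R$.

The following result holds for any coefficients. It is a higher-dimensional
form of a commutation argument that Abels \cite{Ab} uses for lines in $V^*$.

\begin{prop}\label{filtration}
The $N$-module $\tilde H_j(X_r;R)$ has a finite filtration with the following
property. For each successive quotient there is a subspace $W\le V^*$ with
$\dim W\le j$ such that all $N_\rho$ with $\rho\not\subseteq W$ act trivially
on that quotient.
\end{prop}
\begin{proof}
Apply Lemma~\ref{shelling} to $M=N$. List the subspaces spanned by subsets of
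the $\alpha_a$ as $W_0=0,W_1,\dots$, in order of non-decreasing dimension. Put
$A_i=\bigcup_{l\le i}N_{W_l}V$. Let $A_i^+\supseteq A_i$ be the union of the
sheets $uV$ for which $C(u)\cap-C(u)$ is one of $W_0,\dots,W_i$.

Add the sheets of $A_i^+$ to $A_i$ in order. By Lemma~\ref{shelling}(2), each
new sheet $uV$ is glued along $u(V\setminus\Omega_u)$, and its cone $C(u)$ is
not linear. By Corollary~\ref{cells}, the inclusion $A_i\to A_i^+$ is a
homotopy equivalence. Let $F_i$ be the common image of their reduced homology
in $\tilde H_j(X_r;R)$, and put $F_{-1}=0$. In the same way, $X_r$ arises from
$A_i^+$ by attaching cells of dimensions $\dim W_l$ with $l>i$. So $F_i$ is
everything once all subspaces of dimension $\le j$ have been listed.

For $g\in N_\rho$ we have $gA_i\subseteq A_i^+$, because $W_l$ is the largest
subspace in the cone generated by $W_l$ and $\rho$. Hence $F_i$ is a submodule.

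Now let $W=W_i$ and $g\in N_\rho$ with $\rho\not\subseteq W$. Choose $\xi\in V$
on which $W$ vanishes and $\rho$ is positive. The group $N_W\cap N_{x+t\xi,r}$
does not depend on $t$. So $(u,x)\mapsto(u,x+t\xi)$, for $u\in N_W$, defines a
flow on $N_WV$. By Lemma~\ref{shelling}(2),
\[
 N_WV\cap A_{i-1}=\bigcup_{l<i}N_{W\cap W_l}V,
\]
and the flow preserves this set.

Write a cycle in $A_i$ as $z=z_1+z_2$, with $z_1$ supported in $N_WV$ and $z_2$
in $A_{i-1}$. Then $\partial z_1$ lies in the intersection. So $z$ is
homologous to $z_1^t+z_2^t$, where $z_1^t$ is the image of $z_1$ at time $t$
and $z_2^t$ is supported in $A_{i-1}$. For $u\in N_W$, all factors of $u^{-1}gu$
belong to rays that are positive on $\xi$. Hence $u^{-1}gu\in N_{x+t\xi,r}$ for
large $t$, and $g$ then fixes $z_1^t$. Thus $(g-1)z$ is homologous to the cycle
$(g-1)z_2^t$ in $A_{i-1}^+$. So $g$ acts trivially on $F_i/F_{i-1}$.
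\end{proof}

From now on, $p$ is invertible in $R$. A closed subgroup $N'\le N$ is an
increasing union of pro-$p$ groups. So its coinvariants are exact on
$R$-modules with open stabilizers, and
\begin{equation}\label{coinv}
 \tilde H_j(X_r;R)_{N'}=\tilde H_j(N'\backslash X_r;R).
\end{equation}

\begin{prop}
For large $r$, we have $\tilde H_j(X_r;R)=0$ whenever $0\le j\le\tau-2$. Hence
$\phi_R(G)\ge\tau-1$.
\end{prop}
\begin{proof}
We may assume $\tau\ge2$, so that $N^{\ab}_{\{0\}}$ is compact. The group
$M_0=(N_{x,r})_{\{0\}}$ is independent of $x$. Take $r$ so large that $M_0$
maps onto $N^{\ab}_{\{0\}}$.

Suppose $\tilde H_j(X_r;R)\ne0$. Take a non-zero quotient in
Proposition~\ref{filtration} and its subspace $W$. Let $N'$ be the closed
normal subgroup generated by the $N_\rho$ with $\rho\not\subseteq W$. It acts
trivially on this quotient. By exactness and \eqref{coinv}, the space
$N'\backslash X_r$ is not acyclic. We show that it is contractible.

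As $\dim W+1<\tau$, Carath\'eodory's theorem shows that the principal weights
in $W$ admit no positive dependence. So they are all positive on some
$\xi\in V$. Let $C=\{\alpha\mid\alpha(\xi)>0\}$. Since $N'$ is $T$-invariant,
it is graded. Order the rays with those in $C$ last. Then $N'N_C$ consists of
the elements whose factors outside $C$ lie in $N'$, so it is closed. Hence
$N'N_CM_0$ is a closed subgroup. It maps onto $N^{\ab}$, and so it equals the
nilpotent group $N$.

Comparing factors, we get $N_\rho\le N'$ for all non-zero rays outside $C$.
Therefore the groups $N'N_{x+t\xi,r}$ increase with $t$, and their union is
$N$. So $(u,x)\mapsto(u,x+t\xi)$, for $t\ge0$, is a well-defined deformation of
$N'\backslash X_r$. It moves every compact set into the image of the sheet
$1V$, which is contractible.
\end{proof}

\begin{prop}
If $\tau<\infty$, then $\phi_R(G)\le\tau-1$.
\end{prop}
\begin{proof}
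Choose principal weights with $0\in\rho_1+\dots+\rho_\tau$. By minimality they
are distinct and span a subspace $W$ of dimension $\tau-1$. Let $N'$ be the
kernel of $N\to\prod_iN^{\ab}_{\rho_i}$, and let $I_i(x,r)$ be the image of
$N_{x,r}$ in $N^{\ab}_{\rho_i}$. The fiber of $N'\backslash X_r$ over $x$ is
$\prod_iN^{\ab}_{\rho_i}/I_i(x,r)$. So $N'\backslash X_r$ is the product of
$W^\perp$ and a $(\tau-1)$-dimensional complex $\bar X_r$ over $V/W^\perp$.

Let $r\le r'$. As $N^{\ab}_{\rho_i}$ is not compact, it has an element $g_i$
outside $I_i(0,r')$. The conditions $g_i\notin I_i(x,r)$ define the interior of
a simplex $\sigma$ in $V/W^\perp$, and $0$ is an interior point. Place $\sigma$
in the base sheet of $\bar X_r$. Its $i$-th facet is fixed by $g_i$, so
$\prod_i(1-g_i)\sigma$ is a reduced cycle. Near $0$, its $2^\tau$ simplices
remain distinct in $\bar X_{r'}$. Hence its image there is a non-zero cycle of
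top dimension. By \eqref{coinv}, the map
$\tilde H_{\tau-1}(X_r;R)\to\tilde H_{\tau-1}(X_{r'};R)$ is non-zero.
\end{proof}

This completes the proof of the Weight Theorem.

\section{Half-spaces in euclidean buildings}\label{sec:half}

Let $\tilde Y$ be a finite product of Bruhat--Tits buildings of semisimple
groups over local function fields. Fix an apartment $\tilde V$ and a chamber
$c$ in its boundary. In this section $N$ is the product of the corresponding
unipotent radicals, $\tilde Q$ is the cocharacter lattice, and
$\tilde B=N\rtimes\tilde Q$.

The stabilizer $N_x$ of a point $x\in\tilde V$ is the product of its
intersections with the root groups, in any order \cite[6.4.9]{BT}. So the $N_x$
form a graded family, whose complex of sheets is $\tilde Y$. A linear form $w$
on $\tilde V$ extends to $\tilde Y$ by $w(u,x)=w(x)$. Let
$\gamma_1,\dots,\gamma_l$ be the simple roots. Write $x\le y$ if
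$\gamma_i(x)\le\gamma_i(y)$ for all $i$, and put
\[
 D(y)=\{(u,x)\mid u\in N_y,\ x\le y\}.
\]
These sets increase with $y$, and every compact set lies in one of them. By
cocompactness, for each radius there is a $\xi\ge0$ such that $D(x+\xi)$
contains the ball of that radius about $x$, for every $x\in\tilde V$. Hence a
bounded neighborhood of $D(y)$ lies in some $D(y+\xi)$. Let $\beta$ be a
Busemann function centered in the interior of $c$.

\begin{lemma}\label{cone}
There are a contractible subcomplex $A\subseteq\tilde Y$ and points
$y,y'\in\tilde V$ such that $D(y)\subseteq A\subseteq D(y')$ and such that
$A\cap\{\beta\le t\}$ is $(l-2)$-connected for every $t$.
\end{lemma}
\begin{proof}
Let $c^-$ be the chamber opposite $c$ in $\partial\tilde V$. By
Lemma~\ref{generic} there is an apartment $\Sigma'$ whose chambers at infinity
are all opposite $c$. Translating by $N$, we may assume that $c^-$ is one of
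them. Let $c'$ be the chamber opposite $c^-$ in $\partial\Sigma'$, and let $N'$
be its unipotent radical. Choose a point $z$ far out in a sector of direction
$c^-$ that is common to $\tilde V$ and $\Sigma'$. Then $M=N'_z$ is so small
that the compact set $\mathcal C$ of chambers of $M\partial\Sigma'$ still
consists of chambers opposite $c$.

Put $A=M\Sigma'$. The flow towards $c'$ moves its compact subsets into
$\Sigma'$, so $A$ is contractible. On each sheet $m\Sigma'$, the superlevel
sets of $\beta$ are convex and bounded, by Lemma~\ref{generic}. Apply
Lemma~\ref{shelling} to $M\le N'$, and add the sheets to $A\cap\{\beta\le t\}$
in order. By Observation~\ref{convex}, only $l$-cells are attached. This gives
the connectivity.

The set $A$ is the union of the sectors with tip $z$ and direction in
$\mathcal C$. Also, $Mc^-$ is a neighborhood of $c^-$. For $y\le z$ far enough
down we have $N_yc^-\subseteq Mc^-$, and $N_y$ fixes $z$. So $D(y)\subseteq A$.
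By compactness, $\mathcal C\subseteq N_{y_1}c^-$ for some $y_1$. Then $A$ lies
in a bounded neighborhood of $D(y_1)$, and hence in some $D(y')$.
\end{proof}

For sufficiently thick buildings of classical type, connectivity results like
the next one underlie Schesler's computation \cite{Sch} of the
$\Sigma$-invariants of Borel groups over $\Z[1/N]$.

\begin{prop}\label{halfspace}
There is a constant $\lambda$ with the following property. Let
$w=\sum c_i\gamma_i$ be a linear form of norm $1$. Assume that some $c_i$ is
negative, or that more than $k$ of them are positive. Then spheres of dimension
$<k$ in $\{w\le0\}\subseteq\tilde Y$ are null-homotopic in $\{w\le\lambda\}$.
\end{prop}
\begin{proof}
For $\xi\ge0$, the deformation $(u,x)\mapsto(u,x+t\xi)$, $t\ge0$, is well
defined. If some $c_i$ is negative, choose $\xi$ with $w(\xi)<0$ and all
$\gamma_i(\xi)>0$. The deformation moves compact subsets of $\{w\le0\}$ into a
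half-space of $\tilde V$, and we are done.

Otherwise choose $\xi\ge0$ with $\gamma_i(\xi)=0$ exactly when $c_i>0$. The
deformation preserves $w$. It moves compact sets into the product of a
euclidean space and the building of the Levi subgroup given by the support of
$w$. There are finitely many such buildings. So we may assume that all $c_i$
are positive and that $k\le l-1$.

Take $A$ from Lemma~\ref{cone}. By the inclusions in that lemma, for each
compact $J\subseteq\tilde B$ there is a $q\in\tilde Q$ with $JA\subseteq qA$.

Let $\delta$ be a disc of dimension $\le k$ in $\tilde Y$ with boundary in
$\{w\le0\}$. Triangulate it so that simplices have images of diameter at most
$1$. For each simplex $s$, choose $b_s\in\tilde B$ such that
$b_s^{-1}\delta(s)$ lies in a fixed ball. For the faces $s'$ of $s$, the
elements $b_s^{-1}b_{s'}$ then lie in a fixed compact set $J\ni1$. Choose
$q_0,\dots,q_k\in\tilde Q$ so that $q_0A$ contains the ball and
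$Jq_jA\subseteq q_{j+1}A$. Put $A_s=b_sq_{\dim s}A$.

Then $\delta(s)\subseteq A_s$, and $A_{s'}\subseteq A_s$ for faces $s'$. The
group $\tilde B$ changes $w$ and $\beta$ by constants. Since
$A\subseteq D(y')$, we have $w\le\max w(\delta(s))+\lambda$ on $A_s$, with
$\lambda$ independent of $w$ and $\delta$.

On $D(y')$, the function $w$ tends to $-\infty$ as $\beta$ does, because all
$c_i$ are positive. So we can choose $t$ with $w\le0$ on each of the finitely
many sets $A_s\cap\{\beta\le t\}$. These sets are $(l-2)$-connected. Hence
there is a map $\delta'$ of the disc with
$\delta'(s)\subseteq A_s\cap\{\beta\le t\}$ for all $s$. As the $A_s$ are
contractible, $\delta$ and $\delta'$ are joined by a homotopy that keeps each
$s$ in $A_s$. On the boundary sphere, this homotopy stays in $\{w\le\lambda\}$.
\end{proof}

\section{Parabolic subgroups and Abels' groups}\label{sec:par}

Let $\cH$ be a connected semisimple $K$-group. We call $\cG\le\cH$
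\emph{horospherical} if each $\cN_v$ is the unipotent radical of a minimal
$K_v$-parabolic of $\cH$. Enlarge $\cT_v$ to a maximal split torus of that
parabolic, and use the notation of Section~\ref{sec:half} for $\cH(K_S)$. Then
$B\le\tilde B$ and $V\le\tilde V$.

\begin{theorem}\label{horo}
If $\cG$ is horospherical, then $\phi(\Gamma)=\min\{d,\tau\}-1$. Moreover,
$\tau$ is the least size of the support of a non-zero form $\sum c_i\gamma_i$
that vanishes on $V$ and has all $c_i\ge0$.
\end{theorem}
\begin{proof}
Call that least size $\tau'$. Each simple root group has a non-compact abelian
quotient that is also a quotient of $N$. So simple roots restrict to principal
weights, and $\tau\le\tau'$.

We claim that $\phi(B)\ge\tau'-1$. If $V=\tilde V$, then $B$ acts properly and
cocompactly on $\tilde Y$, and $\phi(B)=\infty$. Otherwise let $\cE$ consist of
the functions $w+\mathrm{const}$, where $w$ has norm $1$ and vanishes on $V$.
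We pull them back to a coset space $Z$ of $\tilde B$. By
Observation~\ref{linear}, applied to the distance from $V$, the set $\cE$ cuts
out $B$. As in Lemma~\ref{compare}, there are $\tilde B$-maps in both
directions between $\tilde Y$ and the Rips complexes of $Z$. They have bounded
displacement. So Proposition~\ref{halfspace} shows that $\cE$ is $k$-good for
all $k<\tau'$, and Lemma~\ref{morse} proves the claim.

Now Section~\ref{sec:wt} gives
$\tau'-1\le\phi(G)\le\phi_\Q(G)=\tau-1\le\tau'-1$. Apply the Envelope Theorem.
\end{proof}

\begin{proof}[Proof of the Parabolic Rank Theorem]
The group $\cG=\cP$ is horospherical, and we compute $\tau$. The forms that
vanish on $V$ are the $w_\chi=\sum_v\log|\chi|_v$, where $\chi$ is a real
combination of $K$-characters of $\cP$.

Let $\Pi$ be the set of absolute simple roots of $\cH$, and let $\Pi_0$ be the
subset belonging to $\cL$. The $\chi$ in question are the Galois-invariant
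vectors orthogonal to $\Pi_0$. For a Galois orbit $O$ in $\Pi\setminus\Pi_0$,
let $\chi_O$ be the projection of $\sum_{\alpha\in O}\alpha$ to $\Pi_0^\perp$.
These vectors form a basis. Distinct simple roots have non-positive inner
products, and the inverse of an irreducible Cartan matrix has positive entries.
So $\chi_O$ has non-negative coefficients. Its support is the union of the
components of $\Pi_0\cup O$ that meet $O$. This is the diagram of a
$K$-isotropic almost $K$-simple factor $\cM_O$ of a Levi subgroup of the
$K$-parabolic of type $\Pi_0\cup O$.

Restriction to $\cT_v$ sends each element of $\Pi$ to $0$ or to a simple
$K_v$-root. The fibers over the simple $K_v$-roots are the local Galois orbits
that survive, and no element outside $\Pi_0$ is sent to $0$. Hence $w_\chi$ has
non-negative coefficients exactly if $\chi$ is a non-negative combination of
the $\chi_O$. The support of $w_{\chi_O}$ has $d(\cM_O)$ elements. Thus
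$\tau=\min_Od(\cM_O)$.

Every group $\cM$ in the statement is a factor of $\cL$ or contains some
$\cM_O$. So $\min_\cM d(\cM)=\min\{d,\tau\}$.
\end{proof}

\begin{cor}
For $n\ge2$ we have $\phi(\mathbf A_n(\OS))=\min\{n-2,|S|-1\}$.
\end{cor}
\begin{proof}
The group $\mathbf A_n$ is horospherical in $\mathrm{PGL}_n$, and $d=\infty$.
Denote the simple roots by $\gamma_{i,v}$, with $1\le i\le n-1$ and $v\in S$.
The subspace $V$ is defined by $\sum_i\gamma_{i,v}=0$ for all $v$ and
$\sum_v\gamma_{i,v}=0$ for all $i$. So the forms that vanish on $V$ have
coefficients $c_{i,v}=a_i+b_v$, and we may normalize $\min_i a_i=0$. Then all
$c_{i,v}$ are non-negative exactly if all $b_v$ are. The minimal supports are
therefore the rows and the columns of the array. Hence $\tau=\min\{n-1,|S|\}$.
\end{proof}

\end{document}
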